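\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathbb B}
\newcommand{\NN}{\mathcal N}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathbf F}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{The corona threshold for multiplier algebras on the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We locate the point at which the corona theorem breaks down for the multiplier algebras of the Besov--Sobolev spaces $B_p^\sigma$ on the unit ball of $\C^n$, $n\ge2$. For $1<p<\infty$ it holds when $0\le p\sigma<1$ and fails when $p\sigma>1$, and one pair of functions accounts for all the failures. Together with the theorem of Costea, Sawyer and Wick, this settles the problem for the Hardy--Sobolev Hilbert spaces: the multiplier algebra of the kernel $(1-\ip zw)^{-s}$, $s>0$, has the corona property exactly when $s\le1$. For $0\le p\sigma<1$ we also prove a Toeplitz corona theorem that needs no Hilbert space structure.
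\end{abstract}

\maketitle

\section{Introduction and preliminaries}

Lindstr\"om, Miihkinen and Norrbo \cite{LMN}, extending work of Cao, He and Zhu \cite{CHZ}, proved that the spectrum of a multiplier of a Bergman--Sobolev space or a Hardy--Sobolev Hilbert space $X$ on the unit ball $\B_n\subset\C^n$ is the closure of its range. This is the one-function case of the problem of finding the spectrum of the multiplier algebra $M(X)$ itself. One says that $M(X)$ has the \emph{corona property} if, whenever $u_1,\dots,u_l\in M(X)$ satisfy
\begin{equation}\label{data}
\inf_{z\in\B_n}\bigl(|u_1(z)|+\dots+|u_l(z)|\bigr)>0,
\end{equation}
there are $G_1,\dots,G_l\in M(X)$ with $\sum u_iG_i=1$. Equivalently, the joint spectrum in $M(X)$ of every finite tuple is the closure of its range, or again, $\B_n$ is dense in the maximal ideal space of $M(X)$.

The spaces just mentioned belong to the Besov--Sobolev scale $B_p^\sigma$ defined below. Carleson's theorem \cite{C} concerns $n=1$, $p=2$, $\sigma=1/2$. In several variables, Costea, Sawyer and Wick \cite{CSW}, building on Ortega and F\`abrega \cite{OF}, showed that \eqref{data} implies $\sum u_iB_p^\sigma=B_p^\sigma$. When $p=2$ and $0\le\sigma\le1/2$ the space has a complete Pick kernel, and they deduced the corona property from the Toeplitz corona theorem \cite{BTV}. They left open both the range $p=2$, $1/2<\sigma<n/2$, between the Drury--Arveson space and the Hardy space, and the case $p\ne2$. For multipliers of Hardy--Sobolev spaces with $p\neq2$, solutions for certain special data were found in \cite{CFO}.

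We show that for $n\ge2$ and $1<p<\infty$
\[
M(B_p^\sigma)\ \text{ has the corona property if }0\le p\sigma<1,\ \text{ and lacks it if }p\sigma>1.
\]
For $p=2$ the answer is thus complete, and the Drury--Arveson space is the last space of the scale with a corona theorem. The borderline $p\sigma=1$ with $p\ne2$ is not decided here. Our counterexample has no bounded solution at all, so it also applies to $H^\infty(\B_n)$. It contradicts the affirmative claim for that algebra in the preprint \cite{P}, whose argument examines only maximal ideals at interior points. Failure in $H^\infty(\B_n)$ would not by itself give the threshold, since the data have to lie in much smaller algebras. To achieve this we make the data oscillate only near circles.

Section 2 introduces two conditions on a space and verifies one of them on each side of the line $p\sigma=1$. Section 3 uses the first condition to describe the finitely generated ideals of $M(X)$. Section 4 contains the counterexample. There we develop two operations on corona data, attachment and connection, which force a bounded solution to take equal values on prescribed discs in a fibre of the data. Such solutions descend to Riemann surfaces on which no uniform bound is possible.

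The positive result is Theorem \ref{leech}, the counterexample is Theorem \ref{counter}, and the two are combined in our main result, Theorem \ref{main}.

We now fix notation. Write $\D=\B_1$, let $R=\sum z_j\partial/\partial z_j$, and put
\[
\rho(z)=1-|z|^2,\qquad d(z,w)=|1-\ip zw|,\qquad k_w(z)=\frac{\rho(w)}{1-\ip zw}.
\]
Let $dv$ be volume measure and $d\tau=\rho^{-n-1}dv$. For $1\le p<\infty$ and $\sigma\ge0$, the space $B_p^\sigma$ consists of the holomorphic functions on $\B_n$ with
\[
\|f\|^p=|f(0)|^p+\int_{\B_n}\bigl(\rho^m|R^mf|\bigr)^p\rho^{p\sigma}\,d\tau<\infty .
\]
All positive integers $m$ with $p(m+\sigma)>n$ give equivalent norms, and we take $m=n+1$. In the notation of \cite{LMN}, $A^p_{\alpha,\beta}=B_p^\sigma$ with $p\sigma=n+1+\alpha-p\beta$ when $\alpha>-1$, and $H^2_\beta=B_2^{n/2-\beta}$. Negative $\sigma$ gives algebras of functions continuous on the closed ball, which have no corona (see \cite{CSW}) and will not be considered. For $\sigma>0$ the space $B_2^\sigma$ has, in an equivalent norm, the kernel $(1-\ip zw)^{-2\sigma}$. Multipliers are bounded functions. If $p\sigma>n$, then $B_p^\sigma$ is a weighted Bergman space and $M(B_p^\sigma)=H^\infty(\B_n)$. We write $u\cdot G=\sum u_iG_i$, and $\lesssim$, $\asymp$ denote inequalities up to constant factors.

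The following known results will be used.
\begin{enumerate}[label=(\Alph*)]
\item\label{rep} If $b>\sigma+n(1-1/p)$, then $c\mapsto\int c(w)k_w^b\,d\tau(w)$ maps $L^p(\rho^{p\sigma}d\tau)$ boundedly onto $B_p^\sigma$ \cite{K,ZZ}.
\item\label{int} Complex interpolation gives $[B_{p_0}^{\sigma_0},B_{p_1}^{\sigma_1}]_\theta=B_p^\sigma$, where $1/p=(1-\theta)/p_0+\theta/p_1$ and $\sigma=(1-\theta)\sigma_0+\theta\sigma_1$ \cite{ZZ}.
\item\label{FR} If $a>n$ and $b>0$, then both $\int_{\B_n}\rho(z)^ad(z,w)^{-a-b}d\tau(z)$ and the integral of $d(\cdot,w)^{-n-b}$ over the unit sphere are $\lesssim\rho(w)^{-b}$ \cite[1.4.10]{R}.
\item\label{baby} If $1<p<\infty$ and $u_1,\dots,u_l\in M(B_p^\sigma)$ satisfy \eqref{data}, then $\sum u_iB_p^\sigma=B_p^\sigma$ \cite[Theorem 2]{CSW}.
\end{enumerate}

\section{Two conditions and examples}

Let $X=B_p^\sigma$. In condition \ref{I}, Lemma \ref{major} and Section 3, vectors carry the $\ell^p$ norm, and $\|g\|^p=\sum\|g_\nu\|^p$ for $g\in X^N$. Elsewhere vectors carry the Euclidean norm. For a holomorphic map $f$ on $\B_n$ put
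\[
\NN(f)=\int_{\B_n}|R^nf(z)|\Bigl(\log\frac e{1-|z|}\Bigr)^{-2}dv(z),\qquad
[f]=\sup_{\varphi\in\Aut(\B_n)}\NN(f\circ\varphi).
\]
By Fatou's lemma, $\NN$, $[\,\cdot\,]$ and $\|\cdot\|$ are lower semicontinuous under locally uniform convergence. The two conditions are as follows.

\begin{enumerate}[label=(\textbf{\Roman*})]
\item\label{I} \emph{There is $C_0\ge1$ such that for every $N$ and every $g\in X^N$ one can find $f\in X$ with $\re f\ge0$ and a function $\Theta\ge0$ satisfying $\|f\|+\|\Theta\|_{L^p(\rho^{p\sigma}d\tau)}\le C_0\|g\|$ and}
\[
\rho^j|R^jg|\le(\re f)^{1-j/m}\,\Theta^{j/m},\qquad 0\le j\le m.
\]
\item\label{II} \emph{Every $f\in H^\infty(\B_n)$ with $[f]<\infty$ belongs to $M(X)$.}
\end{enumerate}

We call $(f,\Theta)$ in \ref{I} a \emph{majorant} of $g$. Our majorants are modelled on the nonlinear holomorphic potentials of Cohn and Verbitsky \cite{CV}.

\begin{lem}\label{major}
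If $1\le p<\infty$ and $0\le p\sigma<1$, then $B_p^\sigma$ satisfies \emph{\ref{I}}.
\end{lem}

\begin{proof}
Put $s=p\sigma$, and fix $t\in(s,1)$ and $b=n+1$. No constant below depends on $N$. Applying \ref{rep} to each coordinate, write $g=\int c(w)k_w^b\,d\tau(w)$ with $\int|c|^p\rho^sd\tau\lesssim\|g\|^p$. For $i\ge0$ let $S_i=\{2^{-i-1}<\rho\le2^{-i}\}$ and
\[
I_{i,j}(z)=\int_{S_i}|c(w)|^p|k_w(z)|^t\Bigl(\frac{\rho(z)}{d(z,w)}\Bigr)^{jp}d\tau(w),\qquad
\alpha_i=I_{i,0}^{1/p},\quad\gamma_i=I_{i,m}^{1/p}.
\]
We have $|k_w|\le2$ and $\rho^j|R^jk_w^b|\lesssim|k_w|^b(\rho/d)^j$. Also $\int_{S_i}|k_w(z)|^bd\tau(w)\lesssim1$ by \ref{FR}. Three applications of H\"older's inequality therefore give
\begin{equation}\label{holder}
\rho^j|R^jg|\lesssim\sum_iI_{i,j}^{1/p}\le\sum_i\alpha_i^{1-j/m}\gamma_i^{j/m}
\le\Bigl(\sum_i\alpha_i\Bigr)^{1-j/m}\Bigl(\sum_i\gamma_i\Bigr)^{j/m}.
\end{equation}

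Discard the indices for which $c=0$ almost everywhere on $S_i$, and set
\[
H_i=\int_{S_i}|c(w)|^pk_w^t\,d\tau(w),\qquad f=\sum_iH_i^{1/p},\qquad\Theta=\sum_i\gamma_i .
\]
Since $|\arg k_w^t|\le t\pi/2<\pi/2$, the principal root is holomorphic and $\re H_i^{1/p}\asymp|H_i|^{1/p}\asymp\alpha_i$. The bound $\alpha_i\lesssim\rho^{-t/p}2^{-i(t-s)/p}\|g\|$ shows that the series for $f$ converges locally uniformly and that $|f(0)|\lesssim\|g\|$. By H\"older's inequality,
\[
\rho^j|R^jH_i|\lesssim\int_{S_i}|c|^p|k_w|^t(\rho/d)^jd\tau\le\alpha_i^p(\gamma_i/\alpha_i)^{j/m}.
\]
The chain rule now gives $\rho^m|R^m(H_i^{1/p})|\lesssim\gamma_i$, so $\rho^m|R^mf|\lesssim\Theta$.

It remains to estimate $\Theta$. Take $0<\eps<t-s$ and put $w_i(z)=\max\{2^i\rho(z),(2^i\rho(z))^{-1}\}$. Then $\Theta^p\lesssim\sum w_i^\eps\gamma_i^p$ by H\"older's inequality, and $w_i(z)\lesssim d(z,w)^2/(\rho(z)\rho(w))$ for $w\in S_i$. Hence
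\[
\Theta(z)^p\lesssim\int_{\B_n}|c(w)|^p\frac{\rho(w)^{t-\eps}\rho(z)^{mp-\eps}}{d(z,w)^{t+mp-2\eps}}\,d\tau(w).
\]
Integrate against $\rho^sd\tau$ and use \ref{FR} with the exponents $mp+s-\eps>n$ and $t-s-\eps>0$. This gives $\int\Theta^p\rho^sd\tau\lesssim\int|c|^p\rho^sd\tau$. By \eqref{holder}, a fixed multiple of $(f,\Theta)$ is a majorant of $g$.
\end{proof}

\begin{lem}\label{mult}
If $1\le p<\infty$ and $p\sigma>1$, then $B_p^\sigma$ satisfies \emph{\ref{II}}.
\end{lem}

\begin{proof}
Let $f$ be bounded with $[f]<\infty$, and first consider $B_1^t$ with $t>1$. Computing its norm with $n$ derivatives, we see that the functions $f\circ\varphi$, $\varphi\in\Aut(\B_n)$, form a bounded subset of $B_1^t$. So do the functions $e_a(z)=\rho(a)^t(1-\ip za)^{-2t}$, by \ref{FR}. By \ref{rep} with $b=2t$, every $g\in B_1^t$ has the form $\int e_a\,d\nu(a)$ with $\|\nu\|\lesssim\|g\|$.

Let $\varphi_a$ be the involutive automorphism exchanging $0$ and $a$, and put $T_ag=e_a\,(g\circ\varphi_a)$. The identity
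\begin{equation}\label{moeb}
1-\ip{\varphi_a(z)}{\varphi_a(w)}=\frac{\rho(a)(1-\ip zw)}{(1-\ip za)(1-\ip aw)}
\end{equation}
shows that $T_ae_w$ is a unimodular multiple of $e_{\varphi_a(w)}$. Thus the operators $T_a$ are uniformly bounded on $B_1^t$. Consequently the functions $fe_a=T_a(f\circ\varphi_a)$ are bounded in $B_1^t$, and $f\in M(B_1^t)$.

For $p>1$ choose $1<t<p\sigma$. Given $q>p$, define $\theta$ and $\sigma_1$ by $1/p=1-\theta+\theta/q$ and $\sigma=(1-\theta)t+\theta\sigma_1$. As $q\to\infty$, $\sigma_1$ tends to $(p\sigma-t)/(p-1)>0$. For large $q$ we therefore have $q\sigma_1>n$, so $f\in M(B_q^{\sigma_1})$. Now apply \ref{int}.
\end{proof}

We next give examples of functions with $[f]<\infty$, and a way to estimate this seminorm without losing a constant factor. Let $n\ge2$ and let $P\colon\C^n\to\C^2$ be the coordinate projection. For a map $h$ on $\B_2$ write $[h]=[h\circ P]$. Each $\psi\in\Aut(\B_2)$ extends to some $\tilde\psi\in\Aut(\B_n)$ with $P\tilde\psi=\psi P$, so $[h\circ\psi]=[h]$. Consider the circles
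\[
E_1=\{(e^{i\theta},0):\theta\in\mathbb R\},\qquad E_2=\{(\cos\theta,\sin\theta):\theta\in\mathbb R\}.
\]
For $E\in\{E_1,E_2\}$ and $0<\kappa\le1$, put $d(z,E)=\min_{\zeta\in E}d(z,\zeta)$ and
\[
U_\kappa(E)=\{z\in\C^2:|z|^2-1<\kappa\,d(z,E)\}.
\]
This open set contains $\overline{\B}_2\setminus E$ and lies in $(1+\kappa)\B_2\setminus E$. Since $d(z,E_1)=|1-|z_1||$,
\begin{equation}\label{ell}
U_\kappa(E_1)\subset\{z:|z_2|^2<(1+\kappa)(1-|z_1|^2)\}.
\end{equation}
A \emph{profile} of a sequence $(h_j)$ of maps on $\B_2$ is a locally uniform limit on $\B_n$ of a subsequence of $h_j\circ P\circ\varphi_j$, for some choice of $\varphi_j\in\Aut(\B_n)$. In examining a profile we may assume that $\varphi_j$ converges either to an automorphism or to a constant in $\partial\B_n$.

\begin{lem}\label{profile}
Let $E\in\{E_1,E_2\}$ and $0<\kappa\le1$.
\begin{enumerate}[label=\upshape(\alph*)]
\item If $h$ is holomorphic on $U_\kappa(E)$, then $[h]\le C_{n,\kappa}\sup_{U_\kappa(E)}|h|$.
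\item If the maps $h_j$ are holomorphic and uniformly bounded on $U_\kappa(E)$, then $\limsup[h_j]\le\sup\{\NN(h):h\text{ is a profile of }(h_j)\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Regard $E$ as a subset of $\partial\B_n$. Fix $\varphi\in\Aut(\B_n)$ and $z\in\B_n$, and put $E'=\varphi^{-1}(E)$, $\delta=d(z,E')$ and $c=\kappa/100$. Let $|\lambda-1|<c\delta$ and $\zeta,\zeta'\in E'$. Then $|\lambda z|^2-1\le3c\delta$ and $d(\lambda z,\zeta)\ge d(z,\zeta)/2$. The triangle inequality for $d^{1/2}$ \cite[5.1.2]{R} gives $d(\zeta,\zeta')\le4\max\{d(z,\zeta),d(z,\zeta')\}$. Therefore
\[
\frac{(|\lambda z|^2-1)\,d(\zeta,\zeta')}{d(\lambda z,\zeta)\,d(\lambda z,\zeta')}\le48c .
\]
By \eqref{moeb} the left side is unchanged when $\varphi$ is applied to the three points, provided $x=\varphi(\lambda z)$ is finite. Choose $\varphi(\zeta)\in E$ with $d(x,\varphi(\zeta))=d(x,E)$, which is positive, and $\varphi(\zeta')=-\varphi(\zeta)$. We obtain $|x|-1\le24c\,d(x,E)$. Hence $|x|<2$ and $|x|^2-1\le72c\,d(x,E)$. It follows that the rational map $\lambda\mapsto\varphi(\lambda z)$ has no pole in $|\lambda-1|<c\delta$, and that $Px\in U_\kappa(E)$. Cauchy's estimates in $\lambda$ give
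\begin{equation}\label{cauchy}
|R^n(h\circ P\circ\varphi)(z)|\lesssim d(z,E')^{-n}\sup_{U_\kappa(E)}|h| .
\end{equation}

The real coordinates of the curve $E'$ are quotients of trigonometric polynomials of degree at most two, so its length is bounded independently of $\varphi$. For $r\le2$ the set $\{z\in\B_n:d(z,E')\le r\}$ is thus covered by $O(1/r)$ sets $\{z\in\B_n:d(z,\zeta)\le2r\}$, each of volume $O(r^{n+1})$. Since $1-|z|\le d(z,E')$, a dyadic decomposition gives, for $0<\eta\le1$,
\[
\int_{1-|z|\le\eta}d(z,E')^{-n}\Bigl(\log\frac e{1-|z|}\Bigr)^{-2}dv
\lesssim\sum_{i\ge1}\min\Bigl\{i^{-2},\Bigl(\log\frac e\eta\Bigr)^{-2}\Bigr\}.
\]
With $\eta=1$, this and \eqref{cauchy} prove (a). The right side tends to zero with $\eta$ and does not involve $\varphi$. So $\NN(h_j\circ P\circ\varphi_j)\to\NN(h)$ along any subsequence converging to a profile $h$, and (b) follows from Montel's theorem.
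\end{proof}

\section{The spectrum of $M(B_p^\sigma)$ when $p\sigma<1$}

For complete Pick spaces the next statement is a form of Leech's theorem \cite{BTV}. Our proof divides a solution in $X$ by a majorant of that same solution. A related fixed point argument for Hardy-type spaces on the disc is due to Kislyakov and Rutsky \cite{KR}. We use instead the iteration of Rubio de Francia \cite{RF}, followed by a minimax argument as in Amar \cite{A}.

\begin{thm}\label{leech}
Let $n\ge1$, $1\le p<\infty$, $0\le p\sigma<1$ and $X=B_p^\sigma$. For $h,u_1,\dots,u_l\in M(X)$ the following are equivalent:
\begin{enumerate}[label=\upshape(\alph*)]
\item $hX\subset u_1X+\dots+u_lX$;
\item $h\in u_1M(X)+\dots+u_lM(X)$.
\end{enumerate}
\end{thm}

\begin{proof}
Only (a)$\Rightarrow$(b) needs proof. The closed subspace $\{(f,Q)\in X\times X^l:u\cdot Q=hf\}$ projects onto $X$. By the open mapping theorem, $u\cdot Q=hf$ can always be solved with $\|Q\|\le C_1\|f\|$. Put $\eps=1/(2C_0(1+C_1))$, with $C_0$ from Lemma \ref{major}. Let $\mathcal K$ be the set of holomorphic maps $G\colon\B_n\to\C^l$ with $u\cdot G=h$ and $|G|\le1/\eps$. It is convex, and compact under locally uniform convergence. We claim that there is $C$ such that, for any finitely many nonzero $g_1,\dots,g_N\in X$, some $G\in\mathcal K$ satisfies
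\begin{equation}\label{finite}
\sum_\nu\|g_\nu G\|^p\le C\sum_\nu\|g_\nu\|^p.
\end{equation}

Let $(f_0,\Theta_0)$ be a majorant of $g=(g_1,\dots,g_N)$. Given $f_i$, choose $Q_i$ with $u\cdot Q_i=hf_i$ and $\|Q_i\|\le C_1\|f_i\|$, and let $(f_{i+1},\Theta_{i+1})$ be a majorant of $\eps(f_i,Q_i)\in X^{l+1}$. The norms of $f_{i+1}$ and $\Theta_{i+1}$ are at most $\|f_i\|/2$. Hence $f=\sum f_i$, $Q=\sum Q_i$ and $\Theta=\sum\Theta_i$ have norms $\lesssim\|g\|$, and $u\cdot Q=hf$. By H\"older's inequality, each of the three maps $\Upsilon=g,f,Q$ satisfies
\[
\eps\rho^j|R^j\Upsilon|\le(\re f)^{1-j/m}\Theta^{j/m},\qquad0\le j\le m.
\]
In particular, the harmonic function $\re f\ge0$ is not identically zero, so it is positive, and $G=Q/f\in\mathcal K$. Put $\theta=(\Theta/|f|)^{1/m}$. Then $\rho^j|R^j\Upsilon|\lesssim|f|\theta^j$, and the chain rule gives $\rho^j|R^j(1/f)|\lesssim\theta^j/|f|$. By the Leibniz rule, each coordinate $G_i$ satisfies
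\[
\rho^m|R^m(gG_i)|\lesssim|f|\theta^m=\Theta ,
\]
with a constant independent of $N$. As $|g(0)G_i(0)|\le\|g\|/\eps$, this proves \eqref{finite}.

Now let $g_1,\dots,g_N$ be unit vectors, and consider the nonempty convex set
\[
\mathcal C=\{x\in\mathbb R^N:\text{ for some }G\in\mathcal K,\ x_\nu\ge\|g_\nu G\|^p\text{ for all }\nu\}.
\]
If it missed $(-\infty,2C)^N$, there would be weights $\lambda_\nu\ge0$ of sum one with $\sum\lambda_\nu x_\nu\ge2C$ on $\mathcal C$. But \eqref{finite}, applied to the functions $(\lambda_\nu+\frac1{2N})^{1/p}g_\nu$, produces $x\in\mathcal C$ with $\sum\lambda_\nu x_\nu\le3C/2$. So the compact sets $\{G\in\mathcal K:\|gG\|^p\le2C\}$, where $g$ runs over the unit sphere of $X$, have the finite intersection property. The coordinates of any common element are multipliers.
\end{proof}

Taking $h=1$ and using \ref{baby}, we obtain the following.

\begin{cor}\label{positive}
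If $1<p<\infty$ and $0\le p\sigma<1$, then $M(B_p^\sigma)$ has the corona property.
\end{cor}

\section{The spectrum of $M(B_p^\sigma)$ when $p\sigma>1$}

Fix $n\ge2$. The construction takes place in $\B=\B_2$, and $n$ enters only through the seminorm $[\,\cdot\,]$. A \emph{disc} will mean a nonempty intersection of $\B$ with a complex affine line, and its \emph{rim} is its boundary circle. Automorphisms of $\B$ are projective maps, and they act transitively on the pairs consisting of a disc and a point of it. Put
\[
\Omega=\{y\in\C^2:1/4<|y|<2\},\qquad y_0=(1/2,0),\qquad\Lambda=2C_{n,1}+1 .
\]
A \emph{marked map} is a pair $\FF=(F,\DD)$ with the following properties.
\begin{itemize}
\item $F$ is holomorphic near $\overline\B$, $F(\overline\B)\subset\Omega$, and $[F]<\Lambda$.
\item $\DD$ is a finite family of discs with pairwise disjoint rims. On each of them $F$ is constant, and this constant is called the \emph{value} of the disc. At least one disc has value $y_0$.
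\end{itemize}
The class of marked maps is invariant under $\Aut(\B)$. Our two operations will be iterated arbitrarily often, so it is essential that they change neither $\Omega$ nor $\Lambda$.

\begin{lem}\label{extend}
Let $Y$ be a finite union of closures of discs, and let $V\subset\C^2$ be an open neighbourhood of $Y$. There are $r>1$ and $C$ such that every $g\in H^\infty(V)$ agrees on $Y$ with some $\tilde g\in H^\infty(r\B)$ satisfying $\|\tilde g\|_\infty\le C\|g\|_\infty$.
\end{lem}

\begin{proof}
For $r_1>1$ close to $1$, the lines containing the discs meet $r_1\B$ in an analytic subset $Y_1\subset V$. By Cartan's Theorem B, restriction maps the Fr\'echet space of holomorphic functions on $r_1\B$ onto that on $Y_1$. Take $1<r<r_1$ and apply the open mapping theorem.
\end{proof}

The first operation attaches many small copies of one marked map along a disc of another. The copies are placed at a dominating sequence, a device that also underlies Sibony's domain \cite{S}.

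\begin{lem}\label{attach}
Let $(F,\DD)$ and $(F^*,\DD^*)$ be marked maps, let $D\in\DD$ and $D^*\in\DD^*$ have the same value $y$, and let $x^*\in D^*$. Given a compact set $K\subset\B$ and $\eps>0$, there are a marked map $(F',\DD')$ and a finite nonempty set $\Phi\subset\Aut(\B)$ such that:
\begin{enumerate}[label=\upshape(\alph*)]
\item $\DD'$ consists of $\DD$ and the discs $\phi(\Delta)$, where $\phi\in\Phi$ and $\Delta\in\DD^*$, and each of these keeps its original value;
\item $|F'-F|<\eps$ and $|F'\circ\phi-F^*|<\eps$ on $K$, for all $\phi\in\Phi$;
\item $|G|\le\max_{\phi\in\Phi}|G(\phi(x^*))|+\eps\|G\|_\infty$ on $K\cap D$, for every bounded holomorphic $G\colon\B\to\C^2$.
\end{enumerate}
\end{lem}

\begin{proof}
After composing each map with an automorphism and enlarging $K$, we may assume that $D=D^*=\D\times\{0\}$ and $x^*=0$. Let $d_h$ be the hyperbolic distance in $\D$, and let $L\ge1$ be a large parameter. All $o(1)$ terms refer to $L\to\infty$ and are uniform in the other variables.

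\emph{The automorphisms.} Take a maximal $L$-separated subset $A_\infty$ of $(\D,d_h)$ containing $0$. Every point of $\partial\D$ is a nontangential limit of points of $A_\infty$. By Fatou's theorem, $\sup_\D|g|=\sup_{A_\infty\setminus\{0\}}|g|$ for all bounded holomorphic $g\colon\D\to\C^2$. By Montel's theorem there is then a finite set $A\subset A_\infty$, containing $0$ and at least one other point, such that
\begin{equation}\label{dominate}
|G|\le\max_{a\in A\setminus\{0\}}|G(a,0)|+\eps\|G\|_\infty\quad\text{on }K\cap D
\end{equation}
for all $G$ as in (c). Let $\psi_0$ be the identity, and for $a\ne0$ put
\[
\psi_a(z)=\Bigl(\frac{|a|}a\,\frac{a-z_1}{1-\bar az_1},\ \frac{\sqrt{1-|a|^2}\,z_2}{1-\bar az_1}\Bigr).
\]
Set $\Phi=\{\psi_a^{-1}:a\in A\setminus\{0\}\}$. Then \eqref{dominate} is (c).

Each $\psi_a$ preserves $D$ and the ellipsoids $W_r=\{|z_2|^2<r^2(1-|z_1|^2)\}$. For $r>1$ we have $\overline\B\setminus E_1\subset W_r\subset r\B$. Let $\omega(z)=z_2(1-z_1)$. The first coordinate of $\psi_a(z)$ differs from $1$ by at most $2\rho(a)/|1-\bar az_1|$. Hence on $W_2$
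\[
|\omega(\psi_a(z))|\le4\Bigl(\frac{\rho(z_1)\rho(a)}{|1-\bar az_1|^2}\Bigr)^{1/4}\,
\frac{\rho(z_1)^{1/4}\rho(a)^{5/4}}{|1-\bar az_1|^{3/2}} .
\]
The expression in parentheses is at most $1$ and tends to $0$ as $d_h(a,z_1)\to\infty$. The last factor has bounded sum over any $1$-separated set, by comparison with the integral in \ref{FR} in dimension one. Thus, for $z\in W_2$,
\begin{equation}\label{sum}
\sum_{a\in A}|\omega(\psi_a(z))|\lesssim1,\qquad
\sum_{a\in A,\ d_h(a,z_1)\ge L/4}|\omega(\psi_a(z))|\le\eta(L),
\end{equation}
where $\eta(L)\to0$.

\emph{An approximate construction.} Choose $1<r\le2$ so that $F$ and $F^*$ are holomorphic near $r\overline\B$. There $|F-y|+|F^*-y|\lesssim|z_2|$. For $0<t<1$ let
\[
H_t(z)=(F^*(z)-y)\frac{1-z_1}{1-tz_1}.
\]
On $W_r$ we have $|H_t|\le C_t|\omega|$ and $|H_t-(F^*-y)|\lesssim\sqrt{1-t}$. Let $t=t(L)$ tend to $1$ so slowly that $C_t\eta(L)\to0$, and put
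\[
F''=F+\sum_{a\in A\setminus\{0\}}H_t\circ\psi_a .
\]
Write $F_0=F$, and $F_a=F^*$ for $a\ne0$. Let $Z_a$ be the set of $z\in W_r$ with $d_h(b,z_1)\ge L/4$ for all $b\in A\setminus\{a\}$. These sets cover $W_r$. From \eqref{sum} and the bound $|F-y|\lesssim\rho(z_1)^{1/2}$ on $W_r$, we get
\begin{equation}\label{local}
F''=F_a\circ\psi_a+o(1)\quad\text{on }Z_a .
\end{equation}

\emph{Restoring the values.} Let $Y$ be the union of the closures of the discs of $\DD\cup\DD^*$ other than $D$. Since their rims miss $E_1$, the set $Y$ lies in $V=W_r\cap\{|z_1|<r_0\}$ for some $r_0<1$. If $e$ is bounded and holomorphic on $V$ and vanishes for $z_2=0$, then $\|e/\omega\|_\infty\lesssim\|e\|_\infty$ by the Schwarz lemma. By Lemma \ref{extend} there is a fixed $r'\in(1,r]$ such that each such $e$ agrees on $Y$ with a holomorphic map $\tilde e$ on $r'\B$ satisfying $|\tilde e|\le C\|e\|_\infty|\omega|$.

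For large $L$ we have $\psi_a^{-1}(V)\subset Z_a$, and, for $b\ne a$,
\[
\psi_b\psi_a^{-1}(V)\subset W_r\cap\{d_h(0,z_1)\ge L/4\}\subset r'\B .
\]
We can therefore define on $V$
\[
e_{a,0}=F_a-F''\circ\psi_a^{-1},\qquad
e_{a,i+1}=-\sum_{b\in A\setminus\{a\}}\tilde e_{b,i}\circ\psi_b\circ\psi_a^{-1}.
\]
All these maps vanish for $z_2=0$. By \eqref{local} and \eqref{sum},
\[
\max_a\|e_{a,0}\|_\infty=o(1),\qquad\max_a\|e_{a,i+1}\|_\infty\le C\eta(L)\max_a\|e_{a,i}\|_\infty.
\]
So $c_a=\sum_i\tilde e_{a,i}$ converges on $r'\B$, and $|c_a|\le o(1)|\omega|$. The map
\[
F'=F''+\sum_{a\in A}c_a\circ\psi_a
\]
is holomorphic near $\overline\B$ and on $W_{r'}$, and it equals $y$ on $D$. By \eqref{sum}, it satisfies \eqref{local} on $Z_a\cap W_{r'}$. On $Y$,
\[
(F'-F'')\circ\psi_a^{-1}=\sum_i(e_{a,i}-e_{a,i+1})=e_{a,0},
\]
that is, $F'\circ\psi_a^{-1}=F_a$. This gives the values required in (a). For large $L$ the sets $\psi_a^{-1}(V)$ are pairwise disjoint, so the rims remain disjoint. Also, for large $L$, \eqref{local} for $F'$ gives (b) and $F'(\overline\B)\subset\Omega$.

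\emph{The seminorm.} Let $L$ run through the integers. By \eqref{ell}, the maps $F'$ are uniformly bounded on a fixed $U_\kappa(E_1)$. Given $\varphi\in\Aut(\B_n)$, choose $a\in A$ hyperbolically nearest to the first coordinate of $\varphi(0)$. All other points of $A$ are at distance at least $L/2$ from that coordinate. By the Schwarz lemma, $P\circ\varphi$ maps any fixed compact subset of $\B_n$ into $Z_a$ once $L$ is large, independently of $\varphi$. Hence every profile of the maps $F'$ is a limit of maps $F_a\circ\psi_a\circ P\circ\varphi$. Lemma \ref{profile} and the lower semicontinuity of $\NN$ give $\limsup[F']\le\max\{[F],[F^*]\}<\Lambda$.
\end{proof}

The second operation joins two discs of the same value by a chain of new ones.

\begin{lem}\label{connect}
Let $(F,\DD)$ be a marked map, and let $D_1,D_2\in\DD$ be distinct discs of the same value $y$. Given a compact set $K\subset\B$ and $\eps>0$, there is a marked map $(F',\DD')$ with $|F'-F|<\eps$ on $K$ and $\DD'\supset\DD$, such that the old discs keep their values, the new discs have value $y$, and the union of the new discs with $D_1$ and $D_2$ is connected.
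\end{lem}

\begin{proof}
\emph{Normalization.} We arrange that $(1,0)$ and $(-1,0)$ lie on the rims of $D_1$ and $D_2$, and that $E_2$ meets no other rim of $\DD$. A disc with equation $\ip zw=\bar w_0$ has the pole $[w:w_0]\in\mathbb{CP}^2\setminus\overline\B$, and automorphisms carry poles to poles. Fix $\xi_1$ on the rim of $D_1$. It is not on the line of $D_2$, so we can choose $\xi_2$ on the rim of $D_2$ such that the projective line through $\xi_1$ and $\xi_2$ contains no pole of a disc of $\DD$. Move $\xi_1,\xi_2$ to $(1,0),(-1,0)$ by an automorphism. Then $z_1$ is nonconstant on every disc of $\DD$, so each rim meets $\{\im z_1=0\}$ in at most two points. The circles $\{(\cos\theta,e^{i\vartheta}\sin\theta):\theta\in\mathbb R\}$, $0\le\vartheta<\pi$, lie in this hyperplane and meet each other only at $(\pm1,0)$. One of them misses all the other rims, and a rotation in $z_2$ takes it to $E_2$.

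\emph{Making $F$ close to $y$ on $E_2$.} Let $\eta>0$. Let $\ell$ be the product of affine functions defining the discs of $\DD$. It has finitely many zeros on $E_2$, and $F=y$ at each of them. Since $\Omega$ is simply connected, there is a continuous $\Gamma\colon E_2\times[0,1]\to\Omega$ with $\Gamma(\cdot,1)=F$ and $\Gamma(\cdot,0)=y$, and with $\Gamma(z,t)=y$ whenever $\ell(z)=0$. The difference $\Gamma-F$ vanishes wherever $(1-t)\ell(z)$ does, and $E_2\times[0,1]\subset\mathbb R^3$. By the Stone--Weierstrass theorem there is a polynomial map $Q$ such that
\[
\Psi(z,t)=F(z)+(1-t)\ell(z)Q(z,t)
\]
maps the compact set $Z=(\overline\B\times\{1\})\cup(E_2\times[0,1])$ into $\Omega$ and satisfies $|\Psi(\cdot,0)-y|<\eta$ on $E_2$.

Put $q=1-z_1^2-z_2^2$. On $\overline\B$ we have $\re q\ge0$, and $q$ vanishes there exactly on $E_2$. Moreover, $q$ omits $(-\infty,0]$ on $U_1(E_2)$. Indeed, if $z=\xi+i\xi'$ with $\xi,\xi'\in\mathbb R^2$ and $q(z)\le0$, then $\xi\perp\xi'$ and $|\xi|\ge1$, whence $d(z,E_2)\le|\xi|-1\le|z|^2-1$. Using principal powers, define
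\[
t_j=(q+e^{-j^2})^{1/j},\qquad F_j(z)=\Psi(z,t_j(z)).
\]
These maps are holomorphic near $\overline\B$ and uniformly bounded on a fixed $U_\kappa(E_2)$. They equal $F$ on the discs of $\DD$ and tend to $F$ locally uniformly in $\B$. The graphs of $t_j$ over $\overline\B$ accumulate only on $Z$, and $t_j=e^{-j}$ on $E_2$. So for large $j$ we have $F_j(\overline\B)\subset\Omega$ and $|F_j-y|<\eta$ on $E_2$.

Consider a profile of $(F_j)$. If $\varphi_j$ tends to an automorphism $\varphi$, the profile is $F\circ P\circ\varphi$. If $\varphi_j$ tends to a constant, the profile is constant, because $|\arg t_j|\le\pi/j$ forces every limit of $t_j\circ P\circ\varphi_j$ to be real, hence constant. By Lemma \ref{profile}, $\limsup[F_j]\le[F]$. Replacing $F$ by $F_j$, we may thus assume that $|F-y|<\eta$ on $E_2$, where $\eta$ is as small as we wish.

\emph{The chain.} For even $j$, let $\zeta_1,\dots,\zeta_j$ be equally spaced points of $E_2$ that include $(\pm1,0)$. Take $\delta_j\in[5j^{-2},6j^{-2}]$ and let $\Delta_i$ be the disc $\ip z{\zeta_i}=1-\delta_j$. Consecutive lines meet at a point of norm $(1-\delta_j)/\cos(\pi/j)<1$, so $\bigcup\Delta_i$ is connected. The line of $D_1$ has the form $z_2=c(1-z_1)$, and it meets $z_1=1-\delta_j$ inside $\B$ when $j$ is large. The same reasoning applies to $D_2$. The intersection point of a new line with a nonparallel line, new or old, is a nonconstant affine function of $\delta_j$. Hence, by avoiding finitely many values of $\delta_j$, we make all rims disjoint. The function
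\[
B_j(z)=\prod_{i=1}^j\Bigl(1-\frac{2\delta_j}{1+\delta_j-\ip z{\zeta_i}}\Bigr)
\]
is holomorphic near $\overline\B$ and vanishes on every $\Delta_i$. For $z\in U_1(E_2)$ and $w=1-\ip z{\zeta_i}$ we have
\[
0\le|z-\zeta_i|^2=|z|^2-1+2\re w\le|w|+2\re w.
\]
Therefore $|\delta_j+w|\gtrsim\delta_j+|w|\gtrsim\delta_j+|z-\zeta_i|^2$. The sum $\sum_i\delta_j/(\delta_j+|z-\zeta_i|^2)$ is bounded by an absolute constant, and it is $O(1/j)$ away from $E_2$. So $|B_j|\le C_2$ on $U_1(E_2)$ with $C_2$ absolute, and $B_j\to1$ locally uniformly there. We choose $\eta$ in the preceding step so that $C_{n,1}C_2\eta<\Lambda$ and the closed ball of radius $2C_2\eta$ about $y$ lies in $\Omega$.

Let $Y$ be the union of the closures of the discs of $\DD$ whose value is not $y$. It is a compact subset of $U_1(E_2)$. Lemma \ref{extend}, applied to $1/B_j-1$, gives holomorphic functions $g_j$ with $g_jB_j=1$ on $Y$ and $g_j\to1$ uniformly on a fixed neighbourhood of $\overline\B$. Put
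\[
F_j'=y+(F-y)B_jg_j .
\]
This map has the required value on every old and new disc. On a relative neighbourhood of $E_2$ in $\overline\B$ we have $|F-y|<\eta$, and thus $|F_j'-y|\le2C_2\eta$ for large $j$. On the rest of $\overline\B$, $F_j'\to F$ uniformly. So $F_j'(\overline\B)\subset\Omega$ for large $j$, and $F_j'\to F$ uniformly on $K$.

Finally, the $F_j'$ are uniformly bounded on a fixed $U_\kappa(E_2)$. If $P\circ\varphi_j$ tends to a constant $\zeta\in E_2$, the resulting profile is $y+(F(\zeta)-y)B$ for a profile $B$ of $(B_j)$, and $\NN$ takes a value at most $C_{n,1}C_2\eta$ on it. Every other profile is constant or of the form $F\circ P\circ\varphi$. By Lemma \ref{profile}, $[F_j']<\Lambda$ for large $j$.
\end{proof}

A \emph{solution} for a marked map $(F,\DD)$ is a holomorphic $G\colon\B\to\C^2$ with $F\cdot G=1$. For a finite set $S\subset\Omega$, we say that a map $G$ \emph{respects} $S$ if, for each $y\in S$, it is constant on the union of all discs of $\DD$ of value $y$. The next lemma shows that a uniform bound for solutions would survive these additional constraints.

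\begin{lem}\label{force}
Suppose that every marked map has a solution bounded by $b$. Then, for every finite $S\subset\Omega$, every marked map has a solution that is bounded by $b$ and respects $S$.
\end{lem}

\begin{proof}
Denote the set of these solutions by $\mathcal S_S(\FF)$. It is compact under locally uniform convergence. Arguing by induction, assume that it is nonempty for all $\FF$, and let $y\in\Omega\setminus S$. We show that $\mathcal S_{S\cup\{y\}}(\FF)\ne\emptyset$ for a given $\FF=(F,\DD)$. Let $Y$ be the union of its discs of value $y$. We may assume that $Y\ne\emptyset$.

We may also assume that $Y$ is connected. Indeed, repeated use of Lemma \ref{connect} gives marked maps that converge to $F$ locally uniformly, retain $\DD$ with its values, and have a connected union of discs of value $y$. A limit of solutions for them that are bounded by $b$ and respect $S\cup\{y\}$ belongs to $\mathcal S_{S\cup\{y\}}(\FF)$.

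Define
\[
\mu=\inf_{(\FF^*,x^*)}\ \max_{G\in\mathcal S_S(\FF^*)}|G(x^*)|,
\]
where $\FF^*$ runs over all marked maps and $x^*$ over the points of its discs of value $y$. Fix $x\in Y$, a compact set $K\subset\B$ and $\eps>0$. Choose $(\FF^*,x^*)$ for which the maximum is less than $\mu+\eps$. By Montel's theorem there are a compact set $K^*\subset\B$ and $\delta>0$ with the following property:
\begin{equation}\label{stable}
\parbox{0.85\textwidth}{if $G$ is holomorphic on $\B$, is bounded by $b$, respects $S$ for $\FF^*$, and satisfies $|F^*\cdot G-1|\le b\delta$ on $K^*$, then $|G(x^*)|<\mu+\eps$.}
\end{equation}

Use Lemma \ref{attach} to attach $\FF^*$ along each disc of $\DD$ of value $y$ in turn. At each step take the error small, and let the compact set contain $K$, $K^*$ and all earlier images $\phi(K^*)$. We obtain a marked map $\FF'$ and a finite set $\Phi$ of automorphisms with $|F'-F|<\eps$ on $K$ and $|F'\circ\phi-F^*|<\delta$ on $K^*$ for all $\phi\in\Phi$. Conclusion (a) of that lemma holds, and (c) holds on all of $K\cap Y$.

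The pair $(\FF',x)$ competes in the definition of $\mu$, so some $G'\in\mathcal S_S(\FF')$ has $|G'(x)|\ge\mu$. On the other hand, \eqref{stable} applies to each $G'\circ\phi$. Hence $|G'(\phi(x^*))|<\mu+\eps$ for all $\phi\in\Phi$, and
\[
|G'|\le\mu+\eps+b\eps\quad\text{on }K\cap Y .
\]
Let $\eps\to0$ while $K$ exhausts $\B$. A subsequence of the maps $G'$ converges to some $G\in\mathcal S_S(\FF)$ with $|G|\le\mu\le|G(x)|$ on $Y$. By the maximum principle, $G$ is constant on each disc of $Y$ through $x$, then on each disc of $Y$ meeting one of these, and so on. Since $Y$ is connected, $G$ is constant on $Y$.
\end{proof}

The averaging argument at the end of the next proof is that of Cole's counterexample for Riemann surfaces; see \cite[Chapter 4]{G}.

\begin{lem}\label{large}
For every $b>0$ there is a marked map with no solution bounded by $b$.
\end{lem}

\begin{proof}
Suppose not, and choose $k\ge2$ with $2^k>b$. The curve
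\[
\Sigma=\{(w_1,w_2):w_1^k-w_2^k=2^{-k},\ |w_2|<1\}
\]
is smooth. It is connected, being a cyclic cover of $\D$ with points of total ramification. It contains $y_0$, and $1/2\le|w|<2$ on it, so $\Sigma\subset\Omega$. Let $\pi\colon\D\to\Sigma$ be a universal covering with $\pi(0)=y_0$. Take a countable dense set $T\subset\D$ that contains $0$ and is invariant under the deck group. Write $T$ as an increasing union of finite sets $T_j\ni0$, and choose $r_j<1$ with $T_j\subset r_j\D$. Then $r_j\to1$.

The map $F_j(z)=\pi(r_jz_1)$, with the discs $z_1=t/r_j$ for $t\in T_j$, is a marked map, since $[F_j]\le2C_{n,1}$ by \eqref{ell} and Lemma \ref{profile}. By Lemma \ref{force} it has a solution $G_j$ that is bounded by $b$ and respects $\pi(T_j)$. A subsequence of the maps $t\mapsto G_j(t/r_j,0)$ converges to a holomorphic $g\colon\D\to\C^2$. We have $|g|\le b$ and $\pi\cdot g=1$, and $g(t)=g(t')$ whenever $t,t'\in T$ and $\pi(t)=\pi(t')$. So $g$ is invariant under the deck group. It descends to $\Sigma$, where $w_1g_1+w_2g_2=1$.

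Average $w_2g_2$ over the group that multiplies $w_1$ and $w_2$ by independent $k$th roots of unity. The orbits of this group are the fibres of $w_2^k\colon\Sigma\to\D$, so the average is $h(w_2^k)$, with $h$ holomorphic on $\D$ and $|h|\le b$. The points with $w_2=0$ give $h(0)=0$, and those with $w_1=0$ give $h(-2^{-k})=1$. The Schwarz lemma yields $b\ge2^k$, a contradiction.
\end{proof}

\begin{thm}\label{counter}
For every $n\ge2$ there are holomorphic functions $u_1,u_2$ on $\B_n$ such that:
\begin{enumerate}[label=\upshape(\alph*)]
\item $1/16\le|u_1|^2+|u_2|^2\le4$ on $\B_n$;
\item $u_1,u_2\in M(B_p^\sigma)$ whenever $1\le p<\infty$ and $p\sigma>1$;
\item the equation $u_1G_1+u_2G_2=1$ has no solution in $H^\infty(\B_n)$.
\end{enumerate}
\end{thm}

\begin{proof}
For $j\ge1$ let $\FF_j^*$ be a marked map with no solution bounded by $j$. By Montel's theorem there are a compact set $K_j\subset\B$ and $0<\delta_j<1$ such that no holomorphic $G$ on $\B$ bounded by $j$ satisfies $|F_j^*\cdot G-1|\le j\delta_j$ on $K_j$.

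Start from any marked map $\FF_0$. Obtain $\FF_j$ from $\FF_{j-1}$ by attaching $\FF_j^*$ along a disc of value $y_0$, and let $\phi_j$ be one of the resulting automorphisms. In this application of Lemma \ref{attach}, use the error $2^{-j}\min_{i\le j}\delta_i$ and a compact set containing $(1-1/j)\overline\B$, $K_j$ and $\phi_i(K_i)$ for all $i<j$. The maps $F_j$ converge locally uniformly to some $F\colon\B\to\overline\Omega$ with $[F]\le\Lambda$ and
\[
|F\circ\phi_j-F_j^*|\le\delta_j\quad\text{on }K_j,\qquad j\ge1 .
\]
If $F\cdot G=1$ with $G$ holomorphic and bounded by some $j$, then $G\circ\phi_j$ contradicts the choice of $K_j$ and $\delta_j$. Put $(u_1,u_2)=F\circ P$. Then (a) is clear, (b) follows from Lemma \ref{mult}, and (c) follows by restriction to $\B_2\times\{0\}$.
\end{proof}

The two halves of the paper now combine to give the main result.

\begin{thm}\label{main}
Let $n\ge2$, $1<p<\infty$ and $\sigma\ge0$. If $p\sigma=1$, assume that $p=2$. The following are equivalent:
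\begin{enumerate}[label=\upshape(\alph*)]
\item $M(B_p^\sigma)$ has the corona property;
\item for every pair $u_1,u_2\in M(B_p^\sigma)$ satisfying \eqref{data}, the equation $u_1G_1+u_2G_2=1$ has a solution in $H^\infty(\B_n)$;
\item $p\sigma\le1$.
\end{enumerate}
\end{thm}

\begin{proof}
Multipliers are bounded, so (a) implies (b). Theorem \ref{counter} shows that (b) implies (c). Finally, (c) implies (a) by Corollary \ref{positive} when $p\sigma<1$, and by the corona theorem for the Drury--Arveson space \cite[Theorem 1]{CSW} when $p=2$ and $\sigma=1/2$.
\end{proof}

\begin{cor}
Let $n\ge2$ and $s>0$. The multiplier algebra of the Hilbert space on $\B_n$ with kernel $(1-\ip zw)^{-s}$ has the corona property if and only if $s\le1$, that is, if and only if the kernel is a complete Pick kernel. In particular, the corona theorem fails for $M(H^2_\beta(\B_n))$ whenever $\beta<(n-1)/2$.
\end{cor}

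\begin{rem}
Let $n\ge2$, $1<p<\infty$, $p\sigma>1$ and $X=B_p^\sigma$. By \ref{baby}, the pair in Theorem \ref{counter} satisfies $u_1X+u_2X=X$, although it generates a proper ideal of $M(X)$. Thus Theorem \ref{leech} also fails everywhere in this range. On the line $p\sigma=1$ with $p\ne2$, neither of our arguments applies.
\end{rem}

\end{document}
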